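\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Heis}{\mathbb H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\be}{\mathbf e}
\newcommand{\ep}{\epsilon}
\newcommand{\Lloc}{{\rm L}_{\rm loc}}

\begin{document}

\title[The vertical axis and contact three-manifolds]{Quasiconformal distortion of the vertical axis and bi-Lipschitz equivalence of contact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

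\begin{abstract}
We construct a quasiconformal homeomorphism of the first Heisenberg group that carries the vertical axis onto a horizontal line, answering a question of Heinonen and Semmes. The construction rests on a general flexibility theorem: every orientation-preserving homeomorphism between closed contact three-manifolds is a uniform limit of homeomorphisms that are bi-Lipschitz for the Carnot--Carath\'eodory metrics. In particular, tightness is not a bi-Lipschitz invariant, and bi-Lipschitz mappings cannot in general be approximated by smooth contact mappings.
\end{abstract}

\maketitle

\section{Introduction}

The first Heisenberg group $\Heis$, with its Carnot--Carath\'eodory metric, contains two distinguished families of lines. A horizontal line, that is, a left coset of a horizontal one-parameter subgroup, is isometric to $\R$. A vertical line, that is, a coset of the center, has Hausdorff dimension two. A quasiconformal homeomorphism of $\Heis$ has an upper gradient in $\Lloc^p$ for some $p>4$ \cite{KR}, and it sends almost every leaf of a foliation by horizontal lines to a locally rectifiable curve. Balogh, Tyson and Wildrick \cite{BTW}, \cite{BTW2} bounded the dimension of the image of an exceptional leaf, as well as the size of the set of leaves whose dimension increases.

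These estimates do not decide whether quasiconformal mappings can tell the two kinds of line apart. In 1997, Heinonen and Semmes \cite[Question 25]{HS} asked whether such a mapping can take the vertical axis onto a locally rectifiable curve; see \cite{DPT} for a recent discussion. Our first result answers this question.

\begin{theorem}\label{axis}
There is a quasiconformal homeomorphism of $\Heis$ onto itself that maps the vertical axis onto a horizontal line.
\end{theorem}

Quasiconformal mappings of $\Heis$ that distort the dimension of Cantor sets were constructed by Balogh \cite{Balogh}. For curves there is an obstruction from contact topology. Using Bennequin's inequality \cite{Bennequin}, Dimitroglou Rizell and Sullivan \cite{DRS} proved that a homeomorphism of a contact three-manifold that is a uniform limit of contactomorphisms cannot take a Legendrian knot onto a transverse knot. In higher dimensions such limits can take isotropic curves to transverse ones, as shown by Stoki\'c \cite{Stokic}. To prove Theorem \ref{axis} we must therefore find mappings that respect the Carnot--Carath\'eodory metric but not the contact topology. It turns out that they are abundant.

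Throughout the paper, contact structures are smooth and cooriented, and a contact three-manifold is oriented by $\alpha\wedge d\alpha$, where $\alpha$ is any contact form.

\begin{theorem}\label{approx}
Let $(M,\xi)$ and $(M',\xi')$ be closed connected contact three-manifolds equipped with Carnot--Carath\'eodory metrics. Every orientation-preserving homeomorphism from $M$ to $M'$ is a uniform limit of bi-Lipschitz homeomorphisms.
\end{theorem}

\begin{corollary}\label{classification}
\begin{itemize}
\item[(i)] Two closed connected contact three-manifolds are bi-Lipschitz equivalent if and only if there is an orientation-preserving homeomorphism between them. In particular, the standard three-sphere is bi-Lipschitz equivalent to every overtwisted three-sphere.
\item[(ii)] There is a bi-Lipschitz homeomorphism of the standard contact three-sphere that is not a uniform limit of smooth contactomorphisms.
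\end{itemize}
\end{corollary}

Obstructions to the quasiconformal equivalence of contact manifolds were found in \cite{Miner}, \cite{FKL} and \cite{PT}. They concern the behavior of noncompact manifolds at infinity. Corollary \ref{classification} shows that for closed three-manifolds nothing beyond the oriented topological type survives.

Theorem \ref{approx} follows from Eliashberg's classification of overtwisted structures \cite{Eliashberg} and the next statement. The Lutz twist, recalled in Section \ref{setting}, is the basic operation that makes a contact structure overtwisted.

\begin{theorem}\label{lutz}
Let $(M,\xi)$ be a closed contact three-manifold, and let a transverse link in $M$ and $\ep>0$ be given. There is a Lutz twist $\xi'$ of $\xi$ along the link, and a bi-Lipschitz homeomorphism $(M,\xi)\to(M,\xi')$ that moves no point more than $\ep$. Both are supported in the $\ep$-neighborhood of the link.
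\end{theorem}

To prove Theorem \ref{lutz}, we use a contact solid torus whose boundary collar has a symmetry, which we call the quarter turn. Regluing the torus by this symmetry produces a Lutz twist. We extend the quarter turn to a bi-Lipschitz self-map of the torus by a form of the Alexander trick. The torus is pushed into itself by contact isotopies, again and again, so that its cross-sections shrink to points, and the quarter turn is repeated in each layer.

There are two difficulties. First, the natural contraction of the torus converges to an annulus rather than to a curve. We deal with this by folding the annulus into a long thin zigzag. This step is in the spirit of Bing's shrinking arguments \cite{Bing} and of the multiscale construction of H\"older mappings by Wenger and Young \cite{WY}. Second, the distortions of successive foldings would accumulate. We prevent this by straightening the metric along the annulus before each folding.

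The paper is organized as follows. Section \ref{setting} collects the facts from contact topology that we use. Section \ref{model} describes the model tube and its quarter turn. The folding is carried out in Section \ref{folding}, and the quarter turn is extended in Section \ref{extension}. We prove Theorems \ref{lutz} and \ref{approx} in Section \ref{twists}, and Theorem \ref{axis} in Section \ref{vertical}. Section \ref{questions} lists some open questions.

\section{The contact setting}\label{setting}

An inner product on a contact structure $\xi$ determines a Carnot--Carath\'eodory distance $d$, the infimum of the lengths of curves tangent to $\xi$. A different inner product gives a locally bi-Lipschitz equivalent distance. Hence contactomorphisms are locally bi-Lipschitz. Contactomorphisms and contact embeddings are always smooth, and they are allowed to reverse the coorientation. We write $D_H\Phi$ for the restriction of $D\Phi$ to $\xi$. A homeomorphism $F$ is \emph{quasiconformal} if
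\begin{equation}\label{qc}
\sup_w\ \limsup_{r\to0}\frac{\max\{d(F(w),F(w')):d(w,w')=r\}}{\min\{d(F(w),F(w')):d(w,w')=r\}}<\infty .
\end{equation}

We refer to \cite{Geiges} for the following standard facts. If $\xi=\ker\alpha$, then each function $h$ is the \emph{Hamiltonian} $\alpha(Y_h)$ of a unique contact vector field $Y_h$. Thus contact isotopies can be cut off by cutting off their Hamiltonians. By Gray's theorem, a compactly supported deformation of contact structures is induced by an isotopy with the same support.

A transverse knot has a neighborhood $\{\rho\le\rho_0\}\times\R/\Z$ with contact form $dt+\rho^2d\vartheta$, where $(\rho,\vartheta)$ are polar coordinates. A \emph{Lutz twist} replaces this form by $h_1(\rho)\,dt+h_2(\rho)\,d\vartheta$. Here the plane curve $(h_1,h_2)$ equals $-(1,\rho^2)$ near $\rho=0$ and $(1,\rho^2)$ near $\rho=\rho_0$. For $\rho>0$ it turns counterclockwise about the origin with nonzero angular speed, through a total angle between $\pi$ and $3\pi/2$. The new contact structure is overtwisted, and its homotopy class as a plane field depends only on the knot.

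\begin{theorem}[Lutz, Eliashberg]\label{known}
Let $M$ be a closed connected oriented three-manifold and let $A\subseteq M$ be closed. All plane fields are cooriented and all contact structures are positive.
\begin{itemize}
\item[(a)] Given a contact structure $\xi$ and a plane field $\eta$, there is a transverse link such that the Lutz twist of $\xi$ along it is homotopic to $\eta$.
\item[(b)] A plane field that is a contact structure near $A$ is homotopic, relative to a neighborhood of $A$, to a contact structure.
\item[(c)] Suppose that $M\setminus A$ is connected. If two contact structures are overtwisted on $M\setminus A$ and homotopic as plane fields relative to a neighborhood of $A$, then they are related by a contactomorphism that is the identity on $A$.
\end{itemize}
\end{theorem}

Part (a) is proved in \cite[Section 4.3]{Geiges}. Parts (b) and (c) go back to \cite{Eliashberg}; in this relative form they are \cite[Theorems 1.1 and 1.2]{BEM}, combined with Gray's theorem.

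\section{The model tube and its quarter turn}\label{model}

\subsection{The model}
Let $W=\R^3$, with coordinates $(x,y,t)$ and contact form
$$\alpha=(1-x^2)\,dt+x\,dy .$$
The \emph{ribbon} is the strip $\cR=\{|x|\le1,\ y=0\}$, and its \emph{edges} are the two lines $\{x=\pm1,\ y=0\}$. We also use the global \emph{jet coordinates}
\begin{equation}\label{jet}
q=x,\qquad p=y-2xt,\qquad z=(1-x^2)t+xy,
\end{equation}
in which $\alpha=dz-p\,dq$. Put $\be=(0,0,1)$. In jet coordinates, translation by $c\be$ adds to $(p,z)$ the $1$-jet of the function $c(1-q^2)$. A mapping $\Phi$ has \emph{periods} $(L',L)$ if $\Phi(w+L'\be)=\Phi(w)+L\be$, and it is \emph{$L$-periodic} if it has periods $(L,L)$. Unless stated otherwise, norms and gradients are Euclidean in the coordinates $(x,y,t)$.

The contact structure is spanned by the translation-invariant vector fields
$$X=\partial_x,\qquad V=\frac{(1-x^2)\partial_y-x\partial_t}{1+x^2},$$
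and $d\alpha(X,V)=1$. In jet coordinates, $V=\partial_p$ and $X=\partial_q+p\partial_z-2t\partial_p$. Let $g_0$ be the inner product for which $X,V$ are orthonormal. If $\Phi^*\alpha=\mu\alpha$, then the matrix of $D_H\Phi$ in this frame has determinant $\mu$.

We have $Y_h=hR-(Vh)X+(Xh)V$, where $R$ is the Reeb field. Put $m=Vy=(1-x^2)/(1+x^2)$. For a smooth function $c$, this formula gives the following.
\begin{itemize}
\item[(H1)] If $h=\frac12c(1-x^2)^2$, the time-one map of $Y_h$ fixes the edges pointwise. Its differential there is $X\mapsto X+4cV$, $V\mapsto V$.
\item[(H2)] If $h=cy$, then $Y_h=-cmX$ on $\{y=0\}$.
\item[(H3)] If $h=\frac12cy^2$, the time-one map fixes $\{y=0\}$ pointwise. Its differential there is $X\mapsto X$, $V\mapsto V-cm^2X$.
\end{itemize}

As $x$ runs through $\R$, the covector $(1-x^2)dt+x\,dy$ takes every direction except that of $-dt$ exactly once. So a diffeomorphism of the $(t,y)$-plane that preserves the direction of $-dt$ lifts to a contactomorphism of $W$. We use two families of such lifts.

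The first is the lift $S_a$ of $(t,y)\mapsto(t,e^{-a}y)$. It is the flow of $xm\,\partial_x-y\,\partial_y$.

The second is associated with a \emph{time change}, meaning an increasing diffeomorphism $T$ of $\R$. We let $\widehat T$ be the lift of $(t,y)\mapsto(T(t),T'(t)y)$. It commutes with $S_a$, and it acts on $\{y=0\}$ by $(x,t)\mapsto(x,T(t))$. If $T(t)=ct$, then $\widehat T(x,y,t)=(x,cy,ct)$.

\subsection{The quarter turn}
The flow $S_a$ preserves $\cR$ and attracts all of $W$ to it. Each orbit in $W\setminus\cR$ crosses the cylinder $x^2+y^2=4$ exactly once, transversally. Thus
$$(\vartheta,a,t)\mapsto S_a(2\cos\vartheta,2\sin\vartheta,t)$$
is a coordinate system on $W\setminus\cR$. By invariance, the contact structure is the kernel of a form $h_1\,dt+h_2\,da+h_3\,d\vartheta$ whose coefficients depend only on $\vartheta$. Evaluating $\alpha$ on the cylinder gives
$$h_1+ih_2=(1-x^2)-ixy=-(1+2e^{2i\vartheta}).$$
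The argument $\phi$ of this function has positive derivative and increases by $4\pi$ around the circle. Dividing by its modulus, we obtain a form $\cos\phi\,dt+\sin\phi\,da+b(\phi)\,d\phi$. Put $\tau=t+b\sin\phi$ and $r=a-b\cos\phi+r_0$, where the constant $r_0$ will be fixed in Section \ref{folding}. Then $(\phi,r,\tau)\in\R/4\pi\Z\times\R^2$ are coordinates on $W\setminus\cR$, and the contact structure is the kernel of
\begin{equation}\label{toric}
\cos\phi\,d\tau+\sin\phi\,dr .
\end{equation}

\begin{definition}
The \emph{quarter turn} is the contactomorphism $\iota(\phi,r,\tau)=(\phi+\pi,r,\tau)$ of $W\setminus\cR$. The \emph{tubes} are the sets $U_a=\cR\cup\{r\ge a\}$.
\end{definition}

The quarter turn reverses the coorientation, preserves each $U_a\setminus\cR$, and commutes with $S_a$ and with translations. Each tube is the product of a smooth closed disc in the $(x,y)$-plane with $\R$. We have $S_aU_b=U_{a+b}$, and the tubes decrease to $\cR$ as $a\to\infty$.

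\subsection{Transferring the quarter turn to a smaller tube}
The periods in our construction tend to infinity, so we need bounds that do not depend on them.

A collection of smooth functions is \emph{bounded} if the functions and each of their partial derivatives are uniformly bounded. A collection of time changes $T$ is bounded if the functions $\log T'$ are. A collection of embeddings or isotopies is bounded if the following hold uniformly on each tube in their domain:
\begin{itemize}
\item the $x$- and $y$-components are bounded;
\item each partial derivative of positive order is bounded, including derivatives in the isotopy parameter;
\item the Jacobian is bounded away from zero.
\end{itemize}
Boundedness is preserved by composition and concatenation. Bounded time changes have bounded lifts, and bounded Hamiltonians supported in a fixed tube generate bounded isotopies.

\begin{lemma}\label{layer}
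Let $T$ be a time change, and let $\Phi_s\colon U_{-1}\to W$, $0\le s\le1$, be an isotopy of contact embeddings with periods $(L',L)$. Suppose that $\Phi_0=\widehat T$ and that $\Phi=\Phi_1$ maps $U_{-1}$ into $U_1$. Then there is an $L$-periodic contactomorphism $F$ of $W\setminus\Phi(\cR)$ onto itself such that
\begin{equation}\label{match}
F=\iota\ \text{ outside }U_1,\qquad F\circ\Phi=\Phi\circ\iota\ \text{ on }U_0\setminus\cR .
\end{equation}
If $T$ and $(\Phi_s)$ range over bounded collections, then $|DF|$, $|DF^{-1}|$ and $|F(w)-w|$ are uniformly bounded on the $F$-invariant set $U_0\setminus\Phi(U_1)$.
\end{lemma}

\begin{proof}
We first interpolate between $\iota$ and $\widehat T\iota\widehat T^{-1}$. Define time changes $T_s$ by $T_s^{-1}=(1-s)\,\mathrm{id}+sT^{-1}$, and put $\iota_s=\widehat T_s\iota\widehat T_s^{-1}$. Since $\iota$ commutes with translations, $\iota_s$ does not change when a constant is added to $T_s^{-1}$. In particular, $\iota_s$ is $L$-periodic.

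Near $t=t_0$, the mapping $\iota_s$ depends only on $T_s^{-1}-T_s^{-1}(t_0)$ on an interval of bounded length about $t_0$. On that interval this function has bounded derivatives in $(s,t)$. Also, $\iota_s$ commutes with every $S_a$. It follows that the Hamiltonian of the contact isotopy $\iota^{-1}\iota_s$ with respect to \eqref{toric} is independent of $r$ and bounded in the coordinates $(\phi,r,\tau)$.

Multiply this Hamiltonian by a fixed function of $r$ that vanishes for $r\le1$ and equals one for $r\ge2$. Compose the resulting time-one map with $\iota$. We obtain an $L$-periodic contactomorphism $\widetilde\iota$ of $W\setminus\cR$ that equals $\iota$ outside $U_1$ and equals $\widehat T\iota\widehat T^{-1}$ on $U_b\setminus\cR$, for a uniformly bounded $b\ge1$.

Next choose a uniformly bounded $a\geq0$ such that $S_a\Phi_s(U_{-1})\subseteq U_b$ for all $s$. Follow the isotopy $S_a\Phi_s$ by $S_{a'}\Phi$, with $a'$ decreasing from $a$ to $0$. This gives an isotopy $\Phi_s'\colon U_{-1}\to U_1$ from $S_a\widehat T$ to $\Phi$. Let $\psi$ be a translation-invariant cutoff function supported in the interior of $U_{-1}$ and equal to one near $U_0$. The Hamiltonian
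$$\bigl(\psi\,\alpha(\partial_s\Phi'_s)\bigr)\circ(\Phi'_s)^{-1},$$
extended by zero, is smooth, $L$-periodic, bounded, and supported in $U_1$. Its time-one map $E$ satisfies $E\circ S_a\widehat T=\Phi$ on $U_0$.

Set $F=E\,\widetilde\iota\,E^{-1}$. Then $F=\iota$ outside $U_1$, and on $U_0\setminus\cR$ we have
$$F\Phi=E\,\widetilde\iota\,S_a\widehat T=E\,S_a\widehat T\,\iota=\Phi\iota .$$
Finally, the coordinate $r$ is uniformly bounded on $E^{-1}(U_0\setminus\Phi(U_1))=U_0\setminus S_a\widehat T(U_1)$. So the bounds for $\widetilde\iota$ also hold there in the coordinates $(x,y,t)$.
\end{proof}

\section{Folding the ribbon}\label{folding}

In this section we isotope a tube to a thin zigzag that runs back and forth across $\cR$. The essential point is that the distortion of the final embedding does not depend on how thin it is.

\begin{proposition}\label{fold}
For a suitable choice of $r_0$, there is a constant $C_0\ge1$ with the following property. For every large $N$ there are a number $0<\ell_N\le C_0/N^2$ and a contact embedding $\Sigma_N\colon U_{-1}\to W$ with periods $(4N,\ell_N)$ such that:
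\begin{itemize}
\item[(i)] $\Sigma_N$ is isotopic, through contact embeddings with the same periods, to $\widehat T_N$, where $T_N(t)=\ell_Nt/(4N)$;
\item[(ii)] the image of $\Sigma_N$ lies within distance $C_0/N$ of $\cR$, and $|D\Sigma_N|\le C_0/N$;
\item[(iii)] in the frame $X,V$ we have $D_H\Sigma_N=e^{\omega}\mathsf M$, where $\omega$ and $\mathsf M$ are $4N$-periodic, $\det\mathsf M=1$, and $|\mathsf M|+|\nabla\mathsf M|+|\nabla\omega|\le C_0$.
\end{itemize}
\end{proposition}

We need two lemmas. The first will be used again in Section \ref{extension}.

\begin{lemma}\label{parameter}
Let $H$ be a smooth function on an interval $I$. Suppose that $H$ has exactly two zeros $q_-<q_+$, both simple and interior, and is positive between them. Put $\theta=\pi^{-1}\int_{q_-}^{q_+}H^{-1/2}$. Then there is a smooth function $\chi$ on $I$ with
\begin{equation}\label{canonical}
\chi'>0,\qquad\chi(q_\pm)=\pm1,\qquad\theta^2H\,(\chi')^2=1-\chi^2 .
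\end{equation}
For $q>q_-$ it is given by
\begin{equation}\label{chi}
\chi=\mathsf c(\varphi/\theta^2),\qquad\mathsf c(s)=\cos\sqrt s,\qquad\varphi(q)=\operatorname{sgn}(q_+-q)\Bigl(\int_q^{q_+}|H|^{-1/2}\Bigr)^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $q>q_-$ write $H=(q_+-q)H_1$ with $H_1>0$. Then
$$\varphi(q)=(q_+-q)\Bigl(\int_0^1\bigl(sH_1(q_+-s(q_+-q))\bigr)^{-1/2}ds\Bigr)^2 .$$
So $\varphi$ is smooth, $\varphi'<0$, and $H(\varphi')^2=4\varphi$. The function $\mathsf c$ is entire, $\mathsf c'<0$ on $(-\infty,\pi^2)$, and $4s(\mathsf c')^2=1-\mathsf c^2$. This proves \eqref{canonical} for $q>q_-$. The mirror image of \eqref{chi} defines $\chi$ for $q<q_+$. The two definitions agree between the zeros because $\cos s=-\cos(\pi-s)$.
\end{proof}

These formulas show that $\theta$ and $\chi$ depend smoothly on parameters. They also give uniform bounds on $\log\theta$, $\log\chi'$ and their derivatives when $H=e^A(1-q^2)$ on a fixed compact interval and $A$ ranges over a bounded collection.

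Fix an even function $k(v)=(1-v^2)\psi(v)$, where $\psi$ is smooth, $0\le\psi\le1$, $\psi=1$ for $|v|\le1.05$, and $\psi=0$ for $|v|\ge1.1$. Fix $\delta>0$ with
$$(5+4\|k'\|_\infty)\,\delta\le10^{-3}.$$
For $n\ge\delta$, take the triangle wave with slopes $\pm1$, period $4n$ and range $[-n,n]$ that vanishes and increases at $0$. Let $\sigma_n$ be its convolution with a fixed smooth even probability density supported in $[-\delta,\delta]$.

A \emph{zigzag} is either one of the functions $\sigma_n$, with period $P=4n$, or one of the functions $s\sigma_\delta$, $0\le s\le1$, with period $P=4\delta$. The zigzags form a piecewise smooth path from $0$ to each $\sigma_N$. Every zigzag satisfies $|\sigma'|\le1$ and $\sigma(t+P/2)=-\sigma(t)$, and it oscillates monotonically between its minimum and its maximum. Moreover, $|\sigma_n'|=1$ outside a set of measure at most $4\delta$ in each period.

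\begin{lemma}\label{key}
Let $\sigma$ be a zigzag, let $q\in\R$, and put $v(t)=q-\sigma(t)$. Suppose that $t_1<t_2$ and $|v(t_1)|,|v(t_2)|\le1+\delta$, and put $\kappa=10^{-3}\min\{1,t_2-t_1\}$.
\begin{itemize}
\item[(a)] If $|v|\le1/2$ somewhere in $[t_1,t_2]$, then $\int_{t_1}^{t_2}k(v)\,dt\ge\kappa$.
\item[(b)] If $\pm v>1/2$ on $[t_1,t_2]$, then $\int_{t_1}^{t_2}(k\pm k')(v)\,dt\le-\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $k\ge0.19$ where $|v|\le0.9$. So it suffices to consider a component $J$ of $\{t\in[t_1,t_2]:|v|>1/2\}$ on which $|v|$ exceeds $0.9$. Such a component can exist only if $\sigma=\sigma_n$ for some $n$.

At one end of $J$ we have $|v|=1/2$. As $|v'|\le1$, the positive part of $k$ contributes at least $\int_{0.5}^{0.9}(1-v^2)\,dv>0.19$ to the integral over $J$. On $J$ the function $|v|$ rises and falls at most once, so it spends time at most $0.2+4\delta$ in $[1,1.1]$. Since $k\ge-0.21$, the negative part of $k$ contributes less than $0.05$. Hence $\int_Jk\ge0.14$, and (a) follows.

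(b) By symmetry, assume that $v>1/2$. We have $k+k'=1-v^2-2v\le-1/4$ on $[1/2,1.05]$. So it suffices to consider a component $J$ of $\{t\in[t_1,t_2]:v>1+\delta\}$ on which $v$ exceeds $1.05$. Again $\sigma=\sigma_n$. On $J$, the function $v$ rises from $1+\delta$ to its maximum $v^*$ and falls back. Therefore
$$\int_Jk'(v)\,|v'|\,dt=2k(v^*)-2k(1+\delta)\le5\delta ,$$
and so $\int_Jk'(v)\,dt\le5\delta+4\delta\|k'\|_\infty\le10^{-3}$. On the other hand,
$$\int_Jk(v)\,dt\le-2\int_{1+\delta}^{1.05}(v^2-1)\,dv<-4\cdot10^{-3}.$$
Hence $\int_J(k+k')\le-10^{-3}$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fold}]
We attach a contact embedding to every zigzag $\sigma$, and then estimate the one attached to $\sigma_N$.

\smallskip
\emph{Step 1: a moving front.} Put
$$u(q,t)=\int_0^tk(q-\sigma(s))\,ds .$$
As $t$ increases, the graph of $u(\cdot,t)$ is raised along a short arc that travels back and forth. Define a mapping into jet coordinates by
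$$\Lambda^0(v,y,t)=\bigl(q,\ u_q(q,t)+y,\ u(q,t)+yv\bigr),\qquad q=v+\sigma(t).$$
For $|v|\le1+\delta$, a direct computation gives
\begin{equation}\label{pullback}
(\Lambda^0)^*(dz-p\,dq)=\bigl(1-v^2-y\sigma'(t)\bigr)\,dt+v\,dy .
\end{equation}
This is a contact form when $|y|<1$, so $\Lambda^0$ is a local diffeomorphism there.

We claim that $\Lambda^0$ is injective on $\{|v|\le1+\delta,\ |y|\le\ep\}$, where $\ep=10^{-4}\delta$. Suppose that $(v_1,y_1,t_1)$ and $(v_2,y_2,t_2)$ have the same image, with $t_1\le t_2$. They have the same $q$, and with $v=q-\sigma(t)$ we get
$$\int_{t_1}^{t_2}k(v)\,dt=y_1v_1-y_2v_2,\qquad\int_{t_1}^{t_2}k'(v)\,dt=y_1-y_2 .$$
By Lemma \ref{key}, $10^{-3}\min\{1,t_2-t_1\}\le5\ep$, so $t_2-t_1\le\delta$. On $[t_1,t_2]$ we therefore have
$$k(v)-v_1k'(v)=1+v_1^2-(v-v_1)^2\ge\tfrac12 .$$
The integral of the left side is $y_2(v_1-v_2)$, which is at most $\ep(t_2-t_1)$. Hence $t_1=t_2$, and the claim follows.

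By the implicit function theorem, for $|x|\le2$ and small $c$ there is a smooth function $\nu(x,c)$ with $\nu(x,0)=x$ such that
\begin{equation}\label{nu}
(1-\nu^2-c,\ \nu)\ \text{ is a positive multiple of }\ (1-x^2,\ x).
\end{equation}
By \eqref{pullback}, the formula $\Lambda(x,y,t)=\Lambda^0(\nu(x,y\sigma'(t)),y,t)$ defines a contact embedding of a box $B=\{|x|\le1+\ep_0,\ |y|\le\ep_0\}$, where $\ep_0>0$ does not depend on $\sigma$. We now fix $r_0$ so that $U_{-1}\subseteq B$.

\smallskip
\emph{Step 2: restoring the translation symmetry.} The $q$-coordinate of $\Lambda$ lies in the interval $I=\{|q|\le\max\sigma+1+\delta\}$. Increasing $t$ by $P$ adds to $\Lambda$ the $1$-jet of the even function
$$H(q)=\int_0^Pk(q-\sigma(t))\,dt .$$
For $q\in I$, apply Lemma \ref{key} to a full period that starts at a time when $|q-\sigma|\le1+\delta$. We find that $H>0$ for $0\le q\le\max\sigma+1/2$, and that $H+H'<0$ for larger $q\in I$. Also, $H\le0$ for $q\ge\max\sigma+1$. Thus $H$ satisfies the hypotheses of Lemma \ref{parameter} on $I$.

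With $\theta$ and $\chi$ from that lemma, define
$$\Xi(q,p,z)=\bigl(\chi(q),\ \chi'(q)\,p+2\chi''(q)\,z,\ \chi'(q)^2z\bigr).$$
This is a contact embedding of $I\times\R^2$, and it is linear in $(p,z)$. By \eqref{canonical}, it takes the $1$-jet of $H$ to that of $\theta^{-2}(1-q^2)$. Hence $\Xi\circ\Lambda\colon B\to W$ is a contact embedding with periods $(P,\theta^{-2})$.

Let $\Sigma_N$ be this embedding for $\sigma=\sigma_N$, and let $\ell_N=\theta^{-2}$. For $\sigma=0$ we have $u=t(1-q^2)$ and $\chi(q)=q$ on $I$, so $\Xi\circ\Lambda$ is the identity by \eqref{jet}. Along the path of zigzags from $0$ to $\sigma_N$, compose on both sides with the lifts of the linear time changes that make the periods equal to $(4N,\ell_N)$. The inner one maps $B$ into $B$, since $P\le4N$. This proves (i).

\smallskip
\emph{Step 3: estimates.} Let $\sigma=\sigma_N$. All constants in this step are independent of $N$. By periodicity we may assume that $0\le t\le4N$.

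During this time, $q-\sigma(t)$ spends a bounded time in the support of $k$. The derivatives of $\sigma$ of positive order are bounded. So $u$ and all its derivatives are bounded. Consequently $\Lambda$ takes values in a region $\{|p|+|z|\le C\}$, and its derivatives of positive order are bounded. By \eqref{pullback} and \eqref{nu}, the determinant of $D_H\Lambda$, computed from the frame $X,V$ to the frame $\partial_q+p\partial_z,\ \partial_p$, is bounded below by a positive constant.

We next estimate $\chi$. It is odd, so we may take $q\ge0$. There $H(q)=H_\infty(q-N)$, where $H_\infty$ does not depend on $N$ and is a positive constant on $(-\infty,-2]$. It follows that $\theta$ is comparable to $N$. It also follows that $\varphi(q)=\varphi_\infty(q-N)$ in \eqref{chi}, where $\varphi_\infty$ does not depend on $N$, has negative derivative, and is a quadratic polynomial on $(-\infty,-2]$. Thus $|\varphi'|\le CN$, and all derivatives of positive order of $\varphi'$ and of $\log|\varphi'|$ are bounded. Moreover $-C/N^2\le\varphi/\theta^2\le\pi^2/4$. From $\chi'=\theta^{-2}\mathsf c'(\varphi/\theta^2)\varphi'$ we conclude that
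\begin{equation}\label{chibounds}
|\chi|\le1+C/N^2,\qquad\chi'\le C/N,\qquad|(\log\chi')^{(j)}|\le C_j\quad(j\ge1).
\end{equation}

So on $\{|p|+|z|\le C\}$, the derivative of $\Xi$ and the last two components of $\Xi$ are $O(1/N)$. In the frame $\partial_q+p\partial_z,\ \partial_p$,
$$D_H\Xi=\chi'\begin{pmatrix}1&0\\(3\chi''p+2\chi'''z)/\chi'&1\end{pmatrix}.$$
By \eqref{chibounds}, the matrix on the right is bounded and has bounded gradient. Finally, for $0\le t\le4N$ the values of $\Xi\circ\Lambda$ lie in a fixed compact subset of $W$, on which the changes of coordinates and of frames are bounded. This proves (ii) and (iii).
\end{proof}

\section{Bi-Lipschitz extension of the quarter turn}\label{extension}

The aim of this section is the following result.

\begin{theorem}\label{alexander}
There is a $1$-periodic homeomorphism $f$ of $W$ that equals $\iota$ outside $U_1$ and is locally bi-Lipschitz for the Carnot--Carath\'eodory metric.
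\end{theorem}

We record the geometry of each successive tube by pulling $g_0$ back to $U_0$. Write the Gram matrix of an inner product $g$ in the frame $X,V$ as $e^{2\lambda}G$, with $\det G=1$. We call $G$ the \emph{normalized matrix} of $g$.

\begin{definition}
A smooth inner product on the contact structure over $U_0$ is \emph{$K$-tame} if it is $L$-periodic for some $L\ge1$ and
$$|G|\le K,\qquad|\nabla G|\le K,\qquad|\nabla\lambda|\le K .$$
\end{definition}

Near the ribbon, the first of these bounds can be reset to an absolute constant.

\begin{lemma}\label{straighten}
For each $K\ge1$ there is $C=C(K)$ with the following property. Let $g$ be $K$-tame with period $L$, and let $0<\ell\le1/C$. Then there are a positive integer multiple $L'$ of $\ell$, a time change $T$, and an isotopy of contactomorphisms of $W$ with periods $(L',L)$ from $\widehat T$ to a mapping $\Theta$, such that on the $1/C$-neighborhood of $\cR$:
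\begin{itemize}
\item[(i)] $\Theta$ takes values in $U_1$, and $|D\Theta|\le C$;
\item[(ii)] the Gram matrix $e^{2\lambda'}G'$ of $\Theta^*g$ satisfies $|G'|\le13$ and $|\nabla G'|+|\nabla\lambda'|\le C$.
\end{itemize}
For fixed $K$, the time changes and the isotopies form bounded collections.
\end{lemma}

\begin{proof}
Mollify $G$ at a scale depending only on $K$. This gives an $L$-periodic matrix $\widetilde G$ on $U_1$ with $G/2\le\widetilde G\le2G$, all of whose derivatives are bounded in terms of $K$. Let $\widetilde g$ be the inner product with Gram matrix $\widetilde G$. Everything below is constructed from $\widetilde g$ and is bounded in terms of $K$. Each Hamiltonian is cut off so that it is supported in $U_2$ and unchanged near $\cR$.

First apply (H1) with $c=-\widetilde g(X,V)/(4\widetilde g(V,V))$, and call the time-one map $\Theta_1$. Then $X$ and $V$ are orthogonal along the edges for $g_1=\Theta_1^*\widetilde g$.

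Let $A(x,t)$ be the $XX$-entry of the normalized matrix of $g_1$ at $(x,0,t)$. For each $t$, apply Lemma \ref{parameter} to $H(q)=(1-q^2)/A(q,t)$ on a fixed neighborhood of $[-1,1]$. We obtain $\theta(t)$ and $\chi(\cdot,t)$. The inverse $Q(\cdot,t)$ of $\chi(\cdot,t)$ fixes $\pm1$ and satisfies
\begin{equation}\label{Q}
A(Q,t)\,Q_x^2\,(1-x^2)=\theta(t)^2\,(1-Q^2).
\end{equation}
The isotopy $(1-s)x+sQ$ is generated by vector fields $\zeta_s(x,t)\partial_x$ that vanish at $x=\pm1$. So $\zeta_s/m$ is smooth. By (H2), the Hamiltonian $-y\zeta_s/m$ has a time-one map $\Theta_2$ that acts on $\cR$ by $(x,t)\mapsto(Q(x,t),t)$. Along $\cR$ it multiplies $\alpha$ by $(1-Q^2)/(1-x^2)$, as one sees by evaluating on $\partial_t$. By \eqref{Q}, the $XX$-entry of the normalized matrix of $\Theta_2^*g_1$ on $\cR$ is $\theta(t)^2$.

For $\kappa\in[1,2]$, let $T$ solve $T'=\kappa\,\theta(T)^2$ with $T(0)=0$. Then $T(t+L')=T(t)+L$, where $L'=\kappa^{-1}\int_0^L\theta^{-2}$. As $L\ge1$, the integral is bounded below in terms of $K$. So if $C$ is large, we can choose $\kappa$ to make $L'$ a multiple of $\ell$.

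Along $\cR$, the mapping $\widehat T$ preserves $X$ and multiplies $\alpha$ by $T'$. Hence the normalized matrix of $g_2=(\Theta_2\widehat T)^*g_1$ has $XX$-entry $1/\kappa$ on $\cR$. On the edges, $V$ is tangent to the edge, so $\Theta_2\widehat T$ preserves the directions of both $X$ and $V$. Thus the function $b=g_2(X,V)/g_2(X,X)$ on $\cR$ vanishes on the edges.

Since $\nabla b$ is bounded, there is a cutoff function $\psi(x)$, depending only on $K$ and supported in $(-1,1)$, such that $|(1-\psi)b|\le1$ on $\cR$. Apply (H3) with $c=\psi b/m^2$, and call the time-one map $\Theta_3$. On $\cR$, the normalized matrix of $\Theta_3^*g_2$ is
$$\begin{pmatrix}1/\kappa&b'/\kappa\\b'/\kappa&\kappa+(b')^2/\kappa\end{pmatrix},\qquad b'=(1-\psi)b .$$
Its trace, and hence its norm, is at most $3$.

Put $\Theta=\Theta_1\Theta_2\widehat T\Theta_3$. The three Hamiltonian flows give an isotopy from $\widehat T$ to $\Theta$. We have $\Theta(\cR)=\Theta_1(\cR)\subseteq U_2$, which gives (i). Replacing $\widetilde g$ by $g$ increases the normalized matrix by at most a factor of $4$, so $|G'|\le12$ on $\cR$. The gradient bounds in (ii) follow from the tameness of $g$ and the bounds on $\Theta$. They imply that $|G'|\le13$ near $\cR$.
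\end{proof}

Straightening followed by folding reproduces the tameness constant.

\begin{proposition}\label{step}
There are constants $K_0,C_1\geq1$ with the following property. If $g$ is $K_0$-tame with period $L$, then there are $L''\ge1$ and a contact embedding $\Phi\colon U_{-1}\to U_1$ with periods $(L'',L)$ such that:
\begin{itemize}
\item[(i)] $|D\Phi|\le1/2$, and $\Phi^*g$ is $K_0$-tame with period $L''$;
\item[(ii)] there is a mapping $F$ as in Lemma \ref{layer} for which $|DF|$, $|DF^{-1}|$ and $|F(w)-w|$ are at most $C_1$ on $U_0\setminus\Phi(U_1)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $K_0=30C_0^2$, and let $C=C(K_0)$ be as in Lemma \ref{straighten}. Fix $N>2CC_0$ so large that Proposition \ref{fold} applies. Apply Lemma \ref{straighten} with $\ell=\ell_N$, and put
$$\Phi=\Theta\circ\Sigma_N,\qquad L''=4NL'/\ell_N .$$
The image of $\Sigma_N$ lies in the $1/C$-neighborhood of $\cR$. Hence $\Phi(U_{-1})\subseteq U_1$ and $|D\Phi|\le CC_0/N\le1/2$.

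The Gram matrix of $\Phi^*g$ is
$$e^{2(\lambda'\circ\Sigma_N+\omega)}\,\mathsf M^{T}(G'\circ\Sigma_N)\,\mathsf M .$$
Here $|G'|\le13$, and the gradients of $G'\circ\Sigma_N$ and $\lambda'\circ\Sigma_N$ are at most $CC_0/N\le1$. By Proposition \ref{fold}(iii), $\Phi^*g$ is $K_0$-tame.

The isotopies of Proposition \ref{fold} and Lemma \ref{straighten} combine to an isotopy from $\widehat{T\circ T_N}$ to $\Phi$ with periods $(L'',L)$. The first of them is a single periodic isotopy, since $N$ is fixed. So the combined isotopies form a bounded collection as $g$ varies, and Lemma \ref{layer} gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{alexander}]
Start with $g_0$, regarded as having period $1$, and apply Proposition \ref{step} repeatedly. We obtain mappings $\Phi_j$ and $F_j$ for $j\ge1$. Put $\Psi_0=\mathrm{id}$ and $\Psi_j=\Phi_1\circ\cdots\circ\Phi_j$. Then each $\Psi_j^*g_0$ is $K_0$-tame, and $|D\Psi_j|\le2^{-j}$. Put
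$$\cK=\bigcap_{j\ge0}\Psi_j(U_0),\qquad A_j=\Psi_j(U_0)\setminus\Psi_{j+1}(U_1).$$
The set $\cK$ is closed, and the layers $A_j$ cover $U_0\setminus\cK$. Define
$$f=\iota\ \text{ outside }U_1,\qquad f=\Psi_jF_{j+1}\Psi_j^{-1}\ \text{ on }A_j,\qquad f=\mathrm{id}\ \text{ on }\cK .$$
Only consecutive layers meet. Their intersection is $\Psi_{j+1}(U_0\setminus U_1)$, and there both formulas give $\Psi_{j+1}\iota\Psi_{j+1}^{-1}$ by \eqref{match}. So $f$ is well defined and $1$-periodic. It preserves each layer and restricts to a contactomorphism of $W\setminus\cK$.

For $w\in U_0\setminus\Phi_{j+1}(U_1)$, the points $w$ and $F_{j+1}(w)$ are joined in $U_0$ by a path of uniformly bounded length. This has two consequences.

First, $f$ and $f^{-1}$ move the points of $A_j$ by at most a constant times $2^{-j}$. Hence they are continuous at $\cK$, and $f$ is a homeomorphism.

Second, write the Gram matrix of $\Psi_j^*g_0$ as $e^{2\lambda}G$. Then $|\lambda(F_{j+1}(w))-\lambda(w)|$ is uniformly bounded. Since $|G|\le K_0$ and $|DF_{j+1}^{\pm1}|\le C_1$, the $g_0$-norms of $D_Hf$ and $D_Hf^{-1}$ on $U_0\setminus\cK$ are bounded by a constant $C_2\ge1$.

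Consider a horizontal curve in $U_0$ from $w$ to $w'$. If it misses $\cK$, then $d(f(w),f(w'))$ is at most $C_2$ times its length. Otherwise, cut it at its first and last points in $\cK$. The same estimate holds for the two outer pieces, by continuity. The endpoints of the middle piece are fixed by $f$. So again $d(f(w),f(w'))$ is at most $C_2$ times the length. As $\cK$ lies in the interior of $U_0$, it follows that $f$ is locally Lipschitz. The same argument applies to $f^{-1}$.
\end{proof}

\section{Lutz twists and bi-Lipschitz approximation}\label{twists}

\begin{proof}[Proof of Theorem \ref{lutz}]
Let $D$ be the closed unit disc. We first work in $D\times\R/\Z$, with the form $\alpha_0=dt+\rho^2d\vartheta$. In the coordinates $(\rho,\vartheta',t)$, where $\vartheta'=\vartheta+2\pi t$,
$$\alpha_0=(1-2\pi\rho^2)\,dt+\rho^2\,d\vartheta' .$$
Call a form \emph{invariant} if it can be written in these coordinates as $\beta+h\,dt$, where $\beta$ is a $1$-form and $h$ is a function on $D$. For $\alpha_0$, the set $\{h\geq0\}$ is the disc $D_*$ of radius $\rho_*=(2\pi)^{-1/2}$. Call an invariant contact form \emph{twisted} if it equals $\alpha_0$ near the boundary and the zero set of $h$ consists of two nested circles.

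A Lutz twist of $\alpha_0$ performed in $\{\rho\le1/4\}$ is twisted. Indeed, $h=h_1-2\pi h_2$, and the turning curve $(h_1,h_2)$ crosses the line $h_1=2\pi h_2$ exactly twice as $\rho$ runs from $0$ to $1$.

Any two twisted forms define contact structures that are related by a contactomorphism equal to the identity near the boundary. This is an argument of Lutz \cite{Lutz}. The contact condition says that $h\,d\beta+\beta\wedge dh$ is a positive area form, so $0$ is a regular value of $h$. After a diffeomorphism of $D$ and multiplication by a positive function, both trivial near $\partial D$, the two forms have the same $h$. The contact condition is then convex in $\beta$, and Gray's theorem applies.

We now produce a twisted form by regluing a tube. Near $\rho=\rho_*$ we have $\rho^{-2}\alpha_0=dz-p\,dq$, where $(q,p,z)=(t,\,2\pi-\rho^{-2},\,\vartheta')$. For a small $\ep'>0$, consider
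$$(x,y,t)\mapsto(q,p,z)=\bigl(t+v,\ \ep'(1-v^2-y),\ \ep'(v-\tfrac13v^3-yv)\bigr),\qquad v=\nu(x,y),$$
with $\nu$ as in \eqref{nu}. This mapping commutes with translations. It pulls $dz-p\,dq$ back to $-\ep'((1-v^2-y)dt+v\,dy)$, which is a negative multiple of $\alpha$. Its last two components embed the segment $\{|x|\le1,\ y=0\}$, and they have nonzero Jacobian along it. So the mapping embeds $U_a/\Z$ for large $a$.

Precomposing with $S_a$, we identify $U_0/\Z$ with a solid torus $\Delta\times\R/\Z$, where $\Delta$ is a disc in the interior of $D$. On $\Delta$, the function $h$ has the sign of $x^2-1$. Thus $\Delta$ consists of two end caps that lie in $D_*$ and a band outside $D_*$ that joins them.

Let $\psi(r)$ equal $1$ for $r\le1/2$ and $0$ for $r\ge1$. Define a diffeomorphism of $U_0/\Z$ by
$$J(\phi,r,\tau)=(\phi+\pi\psi(r),\,r,\,\tau),\qquad J=\mathrm{id}\ \text{ on }\cR .$$
It commutes with translations and equals $\iota$ near the boundary. There $J^*\alpha_0$ is a negative invariant multiple of $\alpha_0$. So we may define an invariant contact form $\alpha_1$ that equals $\alpha_0$ outside $\Delta\times\R/\Z$ and equals $J^*\alpha_0$ times a negative function inside.

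For $\alpha_1$, the part of $\Delta$ where $h>0$ is the preimage under $J$ of the band. Hence it is itself a band. The function $h$ is unchanged near $\partial\Delta$, so this band joins the two arcs of $\partial\Delta$ that lie in $D_*$. The whole set $\{h\geq0\}$ is therefore a disc with one band attached, that is, an annulus. So $\alpha_1$ is twisted.

Let $f$ be given by Theorem \ref{alexander}. On $U_0/\Z$, the mapping $J^{-1}\circ f$ is locally bi-Lipschitz from $\ker\alpha_0$ to $\ker\alpha_1$, and it is the identity near the boundary. Extend it by the identity and compose with the contactomorphism found above. We obtain a locally bi-Lipschitz homeomorphism $\widetilde f$ from $\ker\alpha_0$ to its Lutz twist, equal to the identity near the boundary of $D\times\R/\Z$.

Finally, lift $\widetilde f$ to $D\times\R$. The lift commutes with $t\mapsto t+1$, so it has bounded displacement. For a large integer $n$, conjugate it by the contact dilation $(\rho,\vartheta,t)\mapsto(\rho/\sqrt n,\vartheta,t/n)$. The result descends to $\{\rho\le1/\sqrt n\}\times\R/\Z$. It maps $\ker\alpha_0$ to a Lutz twist and moves points by $O(1/\sqrt n)$. Insert it in a standard neighborhood of each component of the link. A locally bi-Lipschitz homeomorphism between compact spaces is bi-Lipschitz, so the proof is complete.
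\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Homeomorphisms of closed three-manifolds are uniform limits of diffeomorphisms \cite{Moise}, \cite{Munkres}. So we may assume that $M'=M$ and that the given homeomorphism is the identity. By Theorems \ref{known}(a) and \ref{lutz}, we may also assume that $\xi$ and $\xi'$ are homotopic as plane fields.

We begin with a local statement. Suppose that two contact structures are homotopic through plane fields that do not change outside a compact subset of the interior of a ball $B$. Then they are related by a bi-Lipschitz homeomorphism supported in $B$. To see this, choose a small transverse knot in $B$ close to $\partial B$, where the homotopy is stationary, and perform the same Lutz twist on both structures. The proof of Theorem \ref{lutz} takes place in a neighborhood of the knot, so each structure is related to its twist by a bi-Lipschitz homeomorphism supported in $B$. The two twists are related by a contactomorphism supported in $B$, by Theorem \ref{known}(c).

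Fix $\ep>0$ and a smooth triangulation of $M$ whose simplices have diameter less than $\ep$. Let $M^{(j)}$ be the $j$-skeleton, with $M^{(-1)}=\emptyset$. We construct contact structures $\xi=\eta_{-1},\eta_0,\dots,\eta_3=\xi'$ such that $\eta_j$ is homotopic to $\xi'$ relative to a neighborhood of $M^{(j)}$.

Let $\zeta_s$ be a homotopy from $\eta_{j-1}$ to $\xi'$ that is stationary on an open set $O\supseteq M^{(j-1)}$. Cover $M^{(j)}\setminus O$ by the interiors of disjoint closed balls of diameter less than $2\ep$, one for each $j$-simplex. Let $\psi\colon M\to[0,1]$ be smooth, supported in these interiors, and equal to one near $M^{(j)}\setminus O$. The plane field $w\mapsto\zeta_{\psi(w)}(w)$ is homotopic to $\eta_{j-1}$ within the balls. It is also homotopic to $\xi'$ relative to a neighborhood of $M^{(j)}$. Apply Theorem \ref{known}(b), with $A$ the union of $M^{(j)}$ and the complement of the open balls. This gives a contact structure $\eta_j$ with the same two properties. For $j=3$ we have $\eta_3=\xi'$.

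By the local statement, applied to one ball at a time, there is a bi-Lipschitz homeomorphism $(M,\eta_{j-1})\to(M,\eta_j)$ that moves no point more than $2\ep$. The composition of these four mappings is within $8\ep$ of the identity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{classification}]
For (i), it remains to show that a bi-Lipschitz homeomorphism preserves orientation. In Darboux charts it has a Pansu differential at some point \cite{Pansu}. This differential is a graded automorphism of $\Heis$, whose Jacobian is the square of its horizontal determinant. So the local degree at that point is $+1$.

For (ii), take an orientation-preserving diffeomorphism of $S^3$ that is not a contactomorphism. By Theorem \ref{approx}, it is a uniform limit of bi-Lipschitz homeomorphisms. They cannot all be uniform limits of contactomorphisms, because the contactomorphisms are $C^0$-closed in the diffeomorphism group \cite{MS}.
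\end{proof}

\section{The vertical axis of the Heisenberg group}\label{vertical}

The complements of a vertical line and of a horizontal line are both circle bundles over the hyperbolic plane, and both cover closed contact manifolds. Theorem \ref{approx} lets us replace their contact structures by ones that can be compared directly.

We recall some facts about the unit sphere $S^3\subseteq\mathbb C^2$; see \cite{Goldman}. Write it as the set of points $[v]$ of $\mathbb{CP}^2$ with $|v_1|^2+|v_2|^2=|v_3|^2$. The group ${\rm SU}(2,1)$ acts on $S^3$ by conformal contactomorphisms. The Cayley transform identifies the complement of a point conformally with $\Heis$, and the stabilizer of that point acts on $\Heis$ by similarities. Consider the circles
$$\mathcal C_0=S^3\cap(\mathbb C\times\{0\}),\qquad\mathcal C_1=S^3\cap\R^2 .$$
If the omitted point lies on $\mathcal C_0$, then $\mathcal C_0$ becomes a vertical line. If it lies on $\mathcal C_1$, then $\mathcal C_1$ becomes a horizontal line.

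Let $\cD$ be the hyperbolic plane, let $\overline\cD$ be its usual compactification, and put $\Omega_i=S^3\setminus\mathcal C_i$. The group ${\rm SU}(1,1)$ has two conformal actions on $S^3$, which we denote by $\gamma\mapsto\gamma_0$ and $\gamma\mapsto\gamma_1$. The first is
$$(z_1,z_2)\mapsto\Bigl(\frac{az_1+b}{\bar bz_1+\bar a},\ \frac{z_2}{\bar bz_1+\bar a}\Bigr),$$
and the second factors through ${\rm SO}_0(2,1)\subseteq{\rm SU}(2,1)$. The $i$th action preserves $\mathcal C_i$. There are continuous equivariant maps
$$\pi_i\colon S^3\to\overline\cD$$
that send $\mathcal C_i$ homeomorphically onto $\partial\cD$ and make $\Omega_i$ a principal circle bundle over $\cD$. In each case the circle action commutes with ${\rm SU}(1,1)$.

Indeed, we may take $\pi_0(z)=z_1$. For $\pi_1$, note that $v_1^2+v_2^2-v_3^2\ne0$ on $\Omega_1$. Normalizing this quantity to be $-2$, we write each point of $\Omega_1$ uniquely as $[a+ib]$, where $a$ lies on the hyperboloid $\cD\subseteq\R^{2,1}$ and $b$ is a unit tangent vector at $a$. Set $\pi_1[a+ib]=a$. We have $b=ca+O(1)$ with $|c|\le1$, so $[a+ib]$ approaches $[a]$ as $a\to\partial\cD$. Hence $\pi_1$ extends continuously to $\mathcal C_1$.

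Both actions are simply transitive on $\Omega_i$, up to their kernels. So $\Omega_i$ carries an invariant Carnot--Carath\'eodory metric $d_i$ that is conformal to the spherical one.

\begin{proposition}\label{complement}
There is a bi-Lipschitz homeomorphism $F\colon(\Omega_0,d_0)\to(\Omega_1,d_1)$ such that the hyperbolic distance between $\pi_1(F(w))$ and $\pi_0(w)$ is bounded.
\end{proposition}

\begin{proof}
Let $\Gamma\subseteq{\rm SU}(1,1)$ be a lift of a torsion-free cocompact Fuchsian group. The closed contact manifolds $M_i=\Gamma\backslash\Omega_i$ are principal circle bundles over the surface $\Gamma\backslash\cD$. Choose the directions of the circle actions so that the bundle orientations agree with the contact orientations, and choose connection forms $\omega_i$.

On any closed oriented surface there are a $1$-form $\beta$ and a function $h$ with $h\,d\beta+\beta\wedge dh>0$. For example, embed the surface in $\R^3$ and perturb it to be convex \cite{Giroux}. For a connection form $\omega$, the form $\alpha_\omega=\beta+\ep h\omega$ satisfies
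\begin{equation}\label{contactcond}
\alpha_\omega\wedge d\alpha_\omega=\ep\,(h\,d\beta+\beta\wedge dh)\wedge\omega+\ep^2h^2\,\omega\wedge d\omega .
\end{equation}
Fix $\ep>0$ so small that this is uniformly positive whenever the curvature of $\omega$ is a convex combination of the curvatures of $\omega_0$ and $\omega_1$.

By Theorem \ref{approx}, there are bi-Lipschitz homeomorphisms from $M_i$, with its original contact structure, to $(M_i,\ker\alpha_{\omega_i})$ that are homotopic to the identity. They lift to bi-Lipschitz homeomorphisms of $\Omega_i$ with bounded displacement. It remains to compare the lifts of $\ker\alpha_{\omega_0}$ and $\ker\alpha_{\omega_1}$.

The difference of the two curvatures is a constant multiple of the area form of $\cD$ plus the differential of a $\Gamma$-invariant $1$-form. In the upper half-plane model, the area form is $d(dx/y)$. So the difference equals $d\mu$, where $\mu$ is a $1$-form on $\cD$ that is bounded together with all its covariant derivatives. The connections $\omega_0+\mu$ and $\omega_1$ have the same curvature, and $\cD$ is simply connected. Hence some bundle isomorphism $\Omega_0\to\Omega_1$ over the identity of $\cD$ pulls $\omega_1$ back to $\omega_0+\mu$. As $\mu$ is bounded, this isomorphism is bi-Lipschitz for the Riemannian metrics $g_\cD+\omega_i^2$.

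By \eqref{contactcond}, the forms $\alpha_{\omega_0+s\mu}$, $0\le s\le1$, are uniformly contact on $\Omega_0$, and they have bounded covariant derivatives. The vector field in the proof of Gray's theorem is therefore bounded, with bounded derivative. Its time-one map is a bi-Lipschitz diffeomorphism of bounded displacement that carries $\ker\alpha_{\omega_0}$ to $\ker\alpha_{\omega_0+\mu}$. Composing the mappings we have constructed gives $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{axis}]
Let $F$ be as in Proposition \ref{complement}, and let $R$ bound the distance between $\pi_1\circ F$ and $\pi_0$. Extend $F$ to $\mathcal C_0$ by $\pi_1^{-1}\circ\pi_0$. Two sequences at bounded hyperbolic distance have the same limit points in $\partial\cD$. So the extension is a continuous bijection of $S^3$, and hence a homeomorphism. It maps $\mathcal C_0$ onto $\mathcal C_1$.

Fix two points $0,\infty\in\partial\cD$. Identify $S^3\setminus\pi_i^{-1}(\infty)$ with $\Heis$ so that $\pi_i^{-1}(0)$ is the origin. Then $F$ becomes a homeomorphism of $\Heis$ that fixes the origin and maps the vertical axis onto a horizontal line. We verify \eqref{qc}.

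Off the axis, $F$ is bi-Lipschitz for metrics that are conformal to the standard one. So the upper limit in \eqref{qc} is bounded there.

Let $\mathbb S$ be the unit sphere about the origin of $\Heis$. Then $\pi_0(\mathbb S)$ is a compact subset of $\overline\cD\setminus\{0,\infty\}$. Adjoining all points of $\cD$ within hyperbolic distance $R$ of it, we obtain another compact subset $E$ of $\overline\cD\setminus\{0,\infty\}$. Thus $\pi_1^{-1}(E)$ lies in an annulus $\{c^{-1}\le d(0,\cdot)\le c\}$ in $\Heis$.

Now let $w$ lie on the axis, and let $r>0$. There is $\gamma\in{\rm SU}(1,1)$ fixing $\infty$ such that the similarity $\gamma_0$ takes the origin to $w$ and takes $\mathbb S$ to the sphere of radius $r$ about $w$. By equivariance, $\gamma_1^{-1}F\gamma_0$ fixes the origin and satisfies the same distance bound $R$ as $F$. So it maps $\mathbb S$ into $\pi_1^{-1}(E)$. As $\gamma_1$ is also a similarity, the ratio in \eqref{qc} at $w$ and $r$ is at most $c^2$. Hence $F$ is quasiconformal.
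\end{proof}

\section{Open problems and questions}\label{questions}

Our construction gives no useful value for the dilatation in Theorem \ref{axis}. By \cite[Theorem 1.1]{BTW}, a continuous mapping of $\Heis$ with an upper gradient in $\Lloc^p$, $p>4$, sends a horizontal line to a set of dimension at most $p/(p-3)$. So it can send such a line onto the vertical axis only if $p\le6$.

\begin{question}
Is there, for every $p<6$, a quasiconformal homeomorphism of $\Heis$ with an upper gradient in $\Lloc^p$ that maps a horizontal line onto the vertical axis?
\end{question}

The mapping in Theorem \ref{lutz} is a smooth contactomorphism outside a compact set, which comes from the set $\cK$ of Section \ref{extension}.

\begin{question}
How small can the Hausdorff dimension of such a singular set be, for a bi-Lipschitz homeomorphism between a tight and an overtwisted contact three-manifold?
\end{question}

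Finally, the quarter turn and the folding are specific to dimension three.

\begin{question}
Is tightness a bi-Lipschitz invariant of closed contact manifolds of dimension five or more?
\end{question}

\end{document}
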